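\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\Large\bf Stability and Instability of Stratified States\\
for the Incompressible Porous Media Equation\\
in Domains with Curved Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible porous media equation in a smooth bounded
domain of $\R^2$ or $\R^3$, near a density which decreases strictly with
height. For a generic domain we determine when such a state is stable:
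this happens if and only if the boundary has exactly two points with a
horizontal tangent plane. In that case, which includes all uniformly
convex domains, every small smooth perturbation gives a global solution.
No condition on the perturbation is needed at the boundary, and the
solution converges to the decreasing rearrangement of its initial density
faster than any power of time. The dissipation is of regularity-loss type.
We close the estimates by a time-weighted energy method in norms built
from orthogonal polynomials on the ball, which commute with the Leray
projection.
\end{abstract}

\section{Introduction}

This paper deals with the incompressible porous media (IPM) equation in a
bounded connected open set $\Om\subset\R^n$, $n=2,3$, with smooth boundary:
\begin{equation}\label{ipm}
\begin{aligned}
&\rho_t+u\cdot\nabla\rho=0,\quad u+\nabla p=-\rho e,\quad \dv u=0
&&\text{in }\Om,\\
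&u\cdot\nu=0&&\text{on }\p\Om .
\end{aligned}
\end{equation}
We prescribe the initial density
\begin{equation}\label{ic}
\rho(x,0)=\rho_0(x).
\end{equation}
Here $x=(x',y)$, where $y$ is the height, $e=\nabla y$, and $\nu$ is the
outer normal. The density $\rho$ is transported by the velocity $u$, which
is given by Darcy's law. Equivalently, $u=-\PP(\rho e)$, where $\PP$ is the
Leray projection. Every function $\rho_s(y)$ is a steady state with $u=0$.
We work under the following conditions.
\begin{enumerate}
\item[{[A1]}] The restriction of $y$ to $\p\Om$ has only nondegenerate
critical points.
\item[{[A2]}] $\rho_s$ is smooth and $\rho_s'<0$ on the closed interval
$y(\overline\Om)$.
\end{enumerate}
We call the critical points in [A1] \emph{horizontal points} and denote
their number by $N(\Om)\ge2$. Condition [A1] is generic: by Sard's theorem
for the Gauss map, any given domain satisfies it for almost every direction
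of gravity. Uniformly convex domains have $N(\Om)=2$, and so do many
nonconvex ones, such as an upright hourglass with rounded ends. An annulus
has $N(\Om)=4$.

For $\rho_s=-y$ in the whole space, the linearized equation damps the
frequency $\xi$ at the rate $|\xi'|^2/|\xi|^2$. In a container of finite
width this rate can be as small as $|\xi|^{-2}$. Decay is therefore
available only at the price of derivatives, which is the decay structure of
regularity-loss type.

The Cauchy problem for the IPM equation was studied by C\'ordoba, Gancedo
and Orive \cite{CGO}. Elgindi \cite{E} proved the asymptotic stability of
the linear profile in $\R^2$ and $\T^2$. Castro, C\'ordoba and Lear
\cite{CCL} treated the flat periodic channel, for perturbations whose
normal derivatives of even order vanish on the walls. The regularity
assumptions and decay rates were improved in \cite{BCP,JK,P,BJPW}.
Very recently, Banihashemi, Mohammadkhani and Nguyen \cite{BMN} proved
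stability of uniformly decreasing profiles in the flat channel in $H^m$,
$m>2$, under compatibility conditions at the walls, and sharp results in
$\R^2$ were obtained in \cite{BCSW,LL}. In the opposite direction, Kiselev
and Yao \cite{KY} constructed solutions with unbounded Sobolev norms. For
the related Stokes-transport system in a channel we refer to \cite{DGL}.

In all of these stability theorems the boundary is absent or flat and
horizontal, and the proofs use the invariance under horizontal
translations. To our knowledge, stability has not been proved in any domain
with a curved wall, not even in the disc. In such a domain no translation
is available, the level sets of the density run into the wall, and they
become tangent to it at the horizontal points.

Our aim is to settle this question for all domains satisfying [A1]. We
prove that $\rho_s$ is asymptotically stable if $N(\Om)=2$ and unstable if
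$N(\Om)\ge3$. The strategy of the stability proof comes from the work of
Liu and Kawashima \cite{LK} on a quasi-linear dissipative plate equation.
Since the dissipation cannot absorb the nonlinear terms of highest order,
they control these terms by the time integral of a low-order norm. Norms
of lower order are estimated through the Duhamel formula, where a loss of
derivatives can be afforded. As in Guo and Tice \cite{GT}, we let the
highest norm grow linearly in time.

To carry this out we need a scale of norms in which the linearized flow is
uniformly bounded. We map $\Om$ onto the unit ball, preserving the height,
and measure regularity by the degree of orthogonal polynomials. The Leray
projection of the ball preserves polynomials of a given degree. This fact
is classical in the theory of rotating fluids; see Backus and Rieutord
\cite{BR}, and Colin de Verdi\`ere and Vidal \cite{CV} for the connection
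with the Legendre operator. The new point is that these norms tolerate both
the variable coefficients created by the change of variables and the
nonlinear transport term. The lowest norm is then estimated by means of the
potential energy and interpolation, following Park \cite{P}. The
instability proof combines the monotonicity of the potential energy with a
geometric obstruction, in the spirit of \cite{KY}.

Section 2 states the results. Section 3 reduces the problem to the ball and
develops the polynomial norms. Section 4 contains the time-weighted energy
estimate and Section 5 the decay estimate. The stability theorem is proved
in Section 6 and the instability theorem in Section 7.

We close this section with some notation. Smooth means $C^\infty$ up to
the boundary. We write $|f|_k$ for the $C^k$ norm, and $\|f\|$ and $(f,g)$
for the norm and inner product of $L^2$. The vertical component of a vector
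$v$ is $v^n$, and $\nabla'$ is the horizontal gradient. The
\emph{decreasing rearrangement} of a function $f$ on $\Om$ is the
nonincreasing function $f^*(y)$ for which $\{f^*>a\}$ and $\{f>a\}$ have the
same volume in $\Om$ for every $a$. If $f\le g$, then $f^*\le g^*$. The
letters $C$ and $c$ stand for positive constants.

\section{Main theorems}

We begin with the stability theorem.

\begin{thm}[Global existence and asymptotic stability]\label{T1}
Assume {\rm[A1]}, {\rm[A2]} and $N(\Om)=2$. There are an integer $M$ and
constants $\varepsilon_0,C>0$ with the following property. If $\rho_0$ is
smooth and
$$\varepsilon:=|\rho_0-\rho_s|_M\le\varepsilon_0,$$
then \eqref{ipm}, \eqref{ic} has a unique global smooth solution. The
rearrangement $\rho^*:=\rho_0^*$ is smooth, and
\begin{equation}\label{main1}
|\rho^*-\rho_s|_2\le C\varepsilon,\qquad
|\rho(t)-\rho^*|_2\le C\varepsilon(1+t)^{-3}.
\end{equation}
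Moreover, for all $k,l\ge0$ there is a constant $C_{k,l}$, depending also
on $\rho_0$, such that
\begin{equation}\label{main2}
|\rho(t)-\rho^*|_k+|u(t)|_k\le C_{k,l}(1+t)^{-l}.
\end{equation}
\end{thm}

\noindent{\bf Remark.} No vanishing, symmetry or compatibility condition is
imposed on $\rho_0$ or $\rho_s$. We have not tried to minimize $M$, which is
far larger than the sharp exponents known in flat geometries.

\medskip
The theorem follows from a local existence result and a priori estimates.

\begin{thm}[Local existence]\label{T2}
For every smooth $\rho_0$, the problem \eqref{ipm}, \eqref{ic} has a unique
maximal smooth solution, defined on an interval $[0,T_*)$. If $T_*<\infty$,
then $\sup_{t<T_*}\|\rho(t)\|_{C^{1,\alpha}}=\infty$ for every
$\alpha\in(0,1)$.
\end{thm}

This is standard, and we only recall the argument. By the regularity theory
of the Neumann problem, $\PP$ is bounded on $H^s(\Om)$ and on
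$C^{1,\alpha}(\overline\Om)$. A function $\rho$ transported by a
divergence-free field $u$ tangent to $\p\Om$ satisfies
$$
\tfrac{d}{dt}\|\rho\|_{H^s}\le
C_s\big(|u|_1\|\rho\|_{H^s}+|\rho|_1\|u\|_{H^s}\big).
$$
Let $\rho^{j+1}$ be $\rho_0$ transported by $-\PP(\rho^je)$. On a time
interval depending only on $\|\rho_0\|_{H^4}$, this sequence is bounded in
every $H^s$ and converges in $L^2$. The $L^2$ estimate for differences
gives uniqueness, and the inequality above gives the continuation
criterion.

To state the a priori estimates we introduce our norms. Let $B$ be the unit
ball of $\R^n$ and $\cP_j$ the space of polynomials of degree at most $j$.
Let $\Pi_j$ be the orthogonal projection of $L^2(B)$ onto
$\cP_j\ominus\cP_{j-1}$, acting componentwise on vectors. We put
$$
f_j=\Pi_jf,\qquad \La f=\sum_{j\ge0}(1+j)f_j,\qquad
(f,g)_m=(\La^mf,\La^mg),\qquad \|f\|_m=\|\La^mf\|,
$$
and denote the corresponding Hilbert space by $\mathcal H^m$. When
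$N(\Om)=2$, Lemma \ref{L1} below lets us regard $\theta=\rho-\rho^*$ as a
function on $B$. We define
\begin{equation}\label{norms}
\begin{split}
E_m(T)&=\sup_{0\le t\le T}
\big\{\|\theta(t)\|_{m-1}+(1+t)^{-1}\|\theta(t)\|_m\big\},\\
I(T)&=\int_0^T(1+t)\|\theta(t)\|_8\,dt .
\end{split}
\end{equation}

\begin{prop}[A priori estimates]\label{AP}
Under the assumptions of Theorem \ref{T1}, with $M$ large and
$\varepsilon_0$ small, every smooth solution on $[0,T]$ satisfies
\begin{equation}\label{ap}
E_{51}(T)+I(T)+\sup_{0\le t\le T}(1+t)^3\|\theta(t)\|_8\le C\varepsilon .
\end{equation}
The constants $M$, $\varepsilon_0$ and $C$ do not depend on $T$.
\end{prop}

Our second main result shows that the condition $N(\Om)=2$ is necessary.

\begin{thm}[Instability]\label{T3}
Assume {\rm[A1]}, {\rm[A2]} and $N(\Om)\ge3$. There are $\delta>0$ and
$\chi\in C_c^\infty(\Om)$ such that, for every $\varepsilon>0$ and
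$\alpha\in(0,1)$, the maximal solution with $\rho_0=\rho_s+\varepsilon\chi$
satisfies
$$
\sup_{t<T_*}|\rho(t)-\rho_s|_1\ge\delta
\qquad\text{or}\qquad
\sup_{t<T_*}\|\rho(t)\|_{C^{1,\alpha}}=\infty .
$$
In particular, $\sup_{t<T_*}|\rho(t)-\rho_s|_2\ge\delta$.
\end{thm}

Thus, under [A1] and [A2], small smooth perturbations of $\rho_s$ stay
small in $C^2$ for all time if and only if $N(\Om)=2$.

\section{Reduction to the ball and polynomial norms}

In Sections 3--6 we assume that $N(\Om)=2$. After a translation and a
common rescaling of $x$ and $t$, we have $y(\overline\Om)=[-1,1]$.

\begin{lem}\label{L1}
There is an orientation-preserving smooth diffeomorphism
$\Psi:\overline B\to\overline\Om$ which preserves the height $y$.
\end{lem}

\begin{proof}
The two horizontal points are the highest and the lowest point of
$\overline\Om$. Near the highest one, $\overline\Om=\{y\le1-f(x')\}$, where
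$f$ has a nondegenerate minimum with value $0$. By the Morse lemma there is
an orientation-preserving local diffeomorphism $g$ of $\R^{n-1}$ with
$f(g(x'))=1-\sqrt{1-|x'|^2}$. For small $\eta>0$, the map
$\Psi_+(x',y)=(g(x'),y)$ sends $\overline B\cap\{y\ge1-2\eta\}$ onto
$\overline\Om\cap\{y\ge1-2\eta\}$. We define $\Psi_-$ near the lowest point
in the same way.

On $\overline\Om\cap\{|y|\le1-\eta\}$ there is a vector field tangent to
$\p\Om$ with vertical component $1$. Its flow identifies this set with
$D\times[-1+\eta,1-\eta]$, where $D$ is the closed $(n-1)$-dimensional disc.
The same holds for $\overline B$, and both identifications can be chosen to
preserve orientation. In these coordinates $\Psi_\pm$ are smooth families of
orientation-preserving diffeomorphisms of $D$, defined for $y$ near
$\pm(1-\eta)$. Any two such diffeomorphisms are smoothly isotopic. This is
clear for an interval and follows from Smale's theorem \cite{S} for the
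$2$-disc. Hence one smooth family on $[-1+\eta,1-\eta]$ agrees with both
near the endpoints, and it defines $\Psi$.
\end{proof}

From now on we write $\rho$ for $\rho\circ\Psi$, and we put
$$
J=\det D\Psi,\qquad G=J^{-1}(D\Psi)^TD\Psi,\qquad
u\circ\Psi=J^{-1}(D\Psi)v .
$$
Volumes in $\Om$ are computed in $B$ with the measure $J\,dx$.

\begin{lem}\label{L2}
For each $k\ge1$ there are $M\ge k$ and $\tau_0,C>0$ such that, if $\rho_0$
is smooth and $|\rho_0-\rho_s|_M\le\tau_0$, then $\rho_0^*$ is smooth on
$[-1,1]$ and $|\rho_0^*-\rho_s|_k\le C|\rho_0-\rho_s|_M$.
\end{lem}

\begin{proof}
Let $\varphi$ be smooth with $|\varphi|_M\le1$, and put
$\rho_\tau=\rho_s+\tau\varphi$ for $0\le\tau\le\tau_0$. If $\tau_0$ is
small, then $\p_y\rho_\tau<0$, and $\rho_\tau|_{\p B}$ has exactly two
critical points. They are nondegenerate and close to the poles. Their
values $a_-(\tau)<a_+(\tau)$ are the extreme values of $\rho_\tau$. Let
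$$V(\tau,a)=\int_{\{\rho_\tau<a\}}J\,dx .$$
The rearrangement is determined by
\begin{equation}\label{rear}
V(\tau,\rho_\tau^*(y))=V(0,\rho_s(y)).
\end{equation}
For $a_-<a<a_+$ the level sets of $\rho_\tau$ meet $\p B$ transversally, so
$V$ is smooth there and $\p_aV>0$.

Near the north pole we use $x'$ and the depth $r=\sqrt{1-|x'|^2}-y\ge0$ as
coordinates. The Morse lemma with a parameter gives coordinates
$\xi=\xi(\tau,x')$ with $\rho_\tau(x',0)=a_-(\tau)+|\xi|^2$. Put
$s=\rho_\tau(x',r)-\rho_\tau(x',0)\ge0$. Then $(\xi,s)$ are coordinates on a
fixed neighborhood of the pole, and $\rho_\tau=a_-+|\xi|^2+s$. Let $J_\tau$
be the density of $J\,dx$ in these coordinates. For small $\sigma\ge0$,
$$
V(\tau,a_-+\sigma)=\sigma^{\frac{n+1}2}
\int_{s>0,\ |\xi|^2+s<1}J_\tau(\sqrt\sigma\,\xi,\sigma s)\,d\xi\,ds .
$$
The integral is positive, and it is an even smooth function of
$\sqrt\sigma$. By Whitney's theorem \cite{W} it is smooth in
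$(\tau,\sigma)$. Hence $V(\tau,a_-+\sigma)^{2/(n+1)}$ is smooth up to
$\sigma=0$, where it vanishes with a positive $\sigma$-derivative. The same
argument applies to the complementary volume at the south pole.

We apply the implicit function theorem to \eqref{rear} away from $y=\pm1$.
Near $y=1$ we apply it to the power $2/(n+1)$ of \eqref{rear}, and near
$y=-1$ to the same power of the complementary volumes. This shows that
$\rho_\tau^*(y)$ is smooth on $[0,\tau_0]\times[-1,1]$. In each step, a
given number of derivatives of the result is bounded by finitely many
derivatives of $\varphi$. So for $M$ large the $C^{k+1}$ norm of
$(\tau,y)\mapsto\rho^*_\tau(y)$ is bounded independently of $\varphi$. At
$\tau=0$ this function equals $\rho_s$, and therefore
$|\rho_\tau^*-\rho_s|_k\le C\tau$. The lemma is the case
$\tau=|\rho_0-\rho_s|_M$.
\end{proof}

We fix $M$ by taking $k=58$ in this lemma, and we put
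$$\theta=\rho-\rho^*,\qquad \kappa(y)=-\p_y\rho^*(y),\qquad b=J/\kappa .$$
For $\varepsilon_0$ small we have
\begin{equation}\label{kap}
\kappa\ge c_0>0,\qquad |\kappa|_{57}\le C,\qquad
|\theta(0)|_{52}\le C\varepsilon,
\end{equation}
with constants depending only on $\Om$ and $\rho_s$. From now on $\PP$ is
the Leray projection of $B$. Its range $H$ consists of the divergence-free
fields tangent to $\p B$ and is orthogonal to all gradients. Since $\Psi$
preserves $y$ and $\rho^*(y)e$ is a gradient, \eqref{ipm} becomes
\begin{align}
&J\theta_t+v\cdot\nabla\theta=\kappa v^n,\label{tr}\\
&Gv+\nabla q=-\theta e,\qquad v\in H.\label{da}
\end{align}

We next collect the properties of the polynomial norms.

\begin{lem}\label{L3}
Let $P\in\cP_j$ and let $f$ be smooth on $\overline B$.
\begin{enumerate}
\item[{\rm(i)}] We have
$$
|P|_k\le C(1+j)^{2k+3}\|P\|,\qquad |f|_k\le C\|f\|_{2k+4},\qquad
\|f\|_m\le C|f|_{m+1}.
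$$
\item[{\rm(ii)}] If $w$ is a smooth vector field tangent to $\p B$, then
$\|w\cdot\nabla P\|\le C|w|_1(1+j)\|P\|$.
\item[{\rm(iii)}] $\PP$ commutes with every $\Pi_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Q(x)=\mathrm{Id}-xx^T$ and consider the Legendre operator
$$
\mathcal L=-\dv(Q\nabla)=-\Delta+(x\cdot\nabla)(x\cdot\nabla+n).
$$
It is symmetric on smooth functions, because $Q\nu=0$ on $\p B$. It
preserves $\cP_j$, and $\mathcal L-j(j+n)$ maps $\cP_j$ into $\cP_{j-1}$.
Hence $\mathcal L=j(j+n)$ on the range of $\Pi_j$. This gives
$\|f\|_{2k}\le C\|(1+\mathcal L)^kf\|\le C|f|_{2k}$, and so the last
inequality in (i).

Markov's inequality on the ball \cite{K} states that
$|\nabla P|_0\le Cj^2|P|_0$. For $j\ge1$ it shows that $|P|\ge|P|_0/2$ on a
subset of $B$ of measure at least $cj^{-2n}$, so that
$|P|_0\le Cj^n\|P\|$. Since $n\le3$, the first inequality in (i) follows.
Summing over $j$ gives the second.

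For (ii), put $\beta=(x\cdot w)/(1-|x|^2)$. Then $|\beta|_0\le C|w|_1$ and
$w=Q(w+\beta x)$. As $0\le Q\le\mathrm{Id}$, we obtain
$$
\|w\cdot\nabla P\|^2\le C|w|_1^2(Q\nabla P,\nabla P)
=C|w|_1^2(\mathcal LP,P)\le C|w|_1^2\,j(j+n)\|P\|^2 .
$$

For (iii), let $w$ be a vector field with components in $\cP_j$. The
Laplacian maps $\cP_{j+1}$ onto $\cP_{j-1}$, so there is $q_1\in\cP_{j+1}$
with $\Delta q_1=\dv w$. The polynomial $x\cdot(w-\nabla q_1)$ has mean zero
on $\p B$. It therefore agrees there with a sum $\sum_{l=1}^{j+1}Y_l$ of
homogeneous harmonic polynomials of degree $l$. Consequently
$$
\PP w=w-\nabla\Big(q_1+\sum_{l=1}^{j+1}Y_l/l\Big),
$$
which has components in $\cP_j$. Since $\PP$ is self-adjoint, it commutes
with the orthogonal projection onto such fields, and hence with $\Pi_j$.
\end{proof}

By (i), a function is smooth exactly when it lies in every $\mathcal H^m$,
and its expansion then converges in every $C^k$.

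\begin{lem}\label{L4}
Let $m\ge1$, and let $f$, $\theta$ and $v$ be smooth, with $v\in H$. Then
\begin{gather}
\|[\La^m,f]\theta\|\le C_m|f|_{m+6}\|\theta\|_{m-1},\qquad
\|f\theta\|_m\le C_m|f|_{m+6}\|\theta\|_m,\label{c1}\\
\|[\La^m,v\cdot\nabla]\theta\|+\|v\cdot\nabla\theta\|_{m-1}
\le C_m\big(\|v\|_8\|\theta\|_m+\|\theta\|_8\|v\|_m\big).\label{c2}
\end{gather}
\end{lem}

\begin{proof}
Multiplication by $f_a$ is symmetric and maps $\cP_j$ into $\cP_{j+a}$.
Therefore
\begin{equation}\label{band}
\Pi_i(f_a\theta_j)=0\qquad\text{if }|i-j|>a .
\end{equation}
With $\omega_{ij}=(1+i)^m-(1+j)^m$ we have
$$[\La^m,f]\theta=\sum_{a,i,j}\omega_{ij}\Pi_i(f_a\theta_j).$$
For $|i-j|\le a$ we have $|\omega_{ij}|\le C(1+a)^m(1+j)^{m-1}$. When $a$
and $i-j$ are fixed, the terms with different $j$ are orthogonal, and
$i-j$ takes at most $2a+1$ values. By Lemma \ref{L3}(i),
$$
\|[\La^m,f]\theta\|\le C\sum_a(1+a)^{m+1}|f_a|_0\,\|\theta\|_{m-1}
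\le C\|f\|_{m+5}\|\theta\|_{m-1}.
$$
This proves both parts of \eqref{c1}.

The two functions on the left of \eqref{c2} are
$\sum\omega_{ij}\Pi_i(v_a\cdot\nabla\theta_j)$ and, after applying
$\La^{m-1}$, the same sum with $\omega_{ij}=(1+i)^{m-1}$. We treat them
together and split the sum into two parts.

First let $a\le j$. By Lemma \ref{L3}(iii) we have $v_a\in H$. So
$v_a\cdot\nabla$ is skew-symmetric and maps $\cP_j$ into $\cP_{j+a}$, and
only terms with $|i-j|\le a$ occur. For these,
$|\omega_{ij}|\le C(1+a)(1+j)^{m-1}$, while Lemma \ref{L3}(ii) gives
$\|v_a\cdot\nabla\theta_j\|\le C|v_a|_1(1+j)\|\theta_j\|$. By the same
orthogonality as before, this part is at most
$$
C\sum_a(1+a)^2|v_a|_1\,\|\theta\|_m\le C\|v\|_8\|\theta\|_m .
$$

Next let $a>j$. We apply \eqref{band} to multiplication by
$\nabla\theta_j\in\cP_j$ and find that only terms with $|i-a|\le j$ occur.
For these, $|\omega_{ij}|\le C(1+a)^m$ and
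$\|v_a\cdot\nabla\theta_j\|\le C|\theta_j|_1\|v_a\|$. When $j$ and $i-a$ are
fixed, the terms with different $a$ are orthogonal. So this part is at most
$$
C\sum_j(1+j)|\theta_j|_1\,\|v\|_m\le C\|\theta\|_8\|v\|_m .
\qedhere
$$
\end{proof}

\section{Time-weighted energy method}

We first indicate the difficulty with the usual energy method. Coordinate
derivatives do not preserve the condition $v\cdot\nu=0$, so the pressure
leaves boundary terms. Tangential derivatives avoid this, but they do not
control the normal derivatives at the horizontal points. The operator $\La$
has neither defect. However, its commutators with $J$, $G$ and $\kappa$
produce the error $\|\theta\|_{m-1}\|\theta\|_m$, which has no small factor.
A direct induction on $m$ would then lose a power of $t$ for each
derivative. We avoid this by a resolvent estimate, so that only the highest
norm is allowed to grow.

In this section $C_m$ depends only on $m$, $\Om$, $c_0$ and
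$|\kappa|_{m+6}$. For $\theta\in L^2$, let $v=v[\theta]$ be the solution of
\eqref{da}. It is obtained from a uniformly elliptic Neumann problem for
$q$, and it is smooth when $\theta$ is smooth.

\begin{lem}\label{L5}
For $m\ge0$ and smooth, possibly complex-valued $\theta$, we have
$\|v\|_m\le C_m\|\theta\|_m$ and
\begin{equation}\label{dis}
\big|(\theta,v^n)_m+(G\La^mv,\La^mv)\big|\le C_m\|v\|_{m-1}\|v\|_m .
\end{equation}
For $m=0$ the left side of \eqref{dis} vanishes.
\end{lem}

\begin{proof}
By Lemma \ref{L3}(iii), $\La^{2m}v\in H$. Testing \eqref{da} with this
field removes the pressure. Since $\La$ acts componentwise, we obtain
$(Gv,v)_m=-(\theta,v^n)_m$, and \eqref{dis} follows from \eqref{c1}. As $G$
is positive definite, \eqref{dis} gives
$\|v\|_m\le C(\|\theta\|_m+\|v\|_{m-1})$. We conclude by induction on $m$.
\end{proof}

Hence $K\theta:=-b^{-1}v^n[\theta]$ defines a bounded operator on each
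$\mathcal H^m$, and \eqref{tr} reads
\begin{equation}\label{ev}
\theta_t+K\theta=-J^{-1}v\cdot\nabla\theta .
\end{equation}

\begin{lem}\label{L6}
For all $m\ge0$ and $t\ge0$ we have $\|e^{-tK}f\|_m\le C_m\|f\|_m$.
\end{lem}

\begin{proof}
Let $z\ne0$ with $|\arg z|\le3\pi/4$. Take a smooth complex-valued
$\theta$, and put $f=(z+K)\theta$ and $v=v[\theta]$. Then
$$z(b\theta,\theta)_m-(v^n,\theta)_m=(bf,\theta)_m .$$
Define the real numbers
$$
A_1=(b\La^m\theta,\La^m\theta)\ge c\|\theta\|_m^2,\qquad
A_2=(G\La^mv,\La^mv)\ge c\|v\|_m^2 .
$$
By \eqref{c1} and \eqref{dis},
$$
|zA_1+A_2|\le C\big(\|f\|_m\|\theta\|_m+|z|\,\|\theta\|_{m-1}\|\theta\|_m
+\|v\|_{m-1}\|v\|_m\big).
$$
In our sector $|zA_1+A_2|\ge c(|z|A_1+A_2)$. Young's inequality therefore
yields
$$
|z|\,\|\theta\|_m^2+\|v\|_m^2\le
C\big(|z|^{-1}\|f\|_m^2+|z|\,\|\theta\|_{m-1}^2+\|v\|_{m-1}^2\big),
$$
and the last two terms are absent when $m=0$. By induction the left side is
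at most $C_m|z|^{-1}\|f\|_m^2$. Thus
$$\|\theta\|_m\le C_m|z|^{-1}\|(z+K)\theta\|_m ,$$
and by density this holds for all $\theta\in\mathcal H^m$.

The operator $z+K$ is invertible for large $|z|$. By the method of
continuity it is invertible in the whole sector, and the norm of its
inverse is at most $C_m/|z|$. For $t>0$ we write
$$e^{-tK}=\frac1{2\pi i}\int_\Gamma e^{zt}(z+K)^{-1}\,dz ,$$
where $\Gamma$ consists of the arc $|z|=1/t$ in the sector and the rays
$\arg z=\pm3\pi/4$, $|z|\ge1/t$. The integral of $|e^{zt}|/|z|$ over
$\Gamma$ is finite and independent of $t$, which proves the lemma.
\end{proof}

We can now bound the norm $E_m(T)$ in \eqref{norms} by the integral $I(T)$.

\begin{prop}\label{P1}
For every $m\ge1$, a smooth solution of \eqref{tr}, \eqref{da} on $[0,T]$
satisfies
$$E_m(T)\le C_m\|\theta(0)\|_m\exp\big(C_mI(T)\big).$$
\end{prop}

\begin{proof}
Put
$$Z(t)=\|\theta(0)\|_m+\int_0^t\|\theta\|_8\|\theta\|_m\,d\tau .$$
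By Lemmas \ref{L4} and \ref{L5}, the right side of \eqref{ev} is at most
$C\|\theta\|_8\|\theta\|_m$ in $\mathcal H^{m-1}$. The Duhamel formula and
Lemma \ref{L6}, and then \eqref{ev} itself, give
\begin{equation}\label{duh}
\|\theta(t)\|_{m-1}\le CZ(t),\qquad
\|\theta_t\|_{m-1}\le C\big(\|\theta\|_{m-1}+\|\theta\|_8\|\theta\|_m\big).
\end{equation}

For the highest order we put $\Theta=\La^m\theta$, apply $\La^m$ to
\eqref{tr}, and take the inner product with $\kappa^{-1}\Theta$. This gives
\begin{align*}
\frac12\frac{d}{dt}(b\Theta,\Theta)
={}&(v^n,\theta)_m-(v\cdot\nabla\Theta,\kappa^{-1}\Theta)\\
&+\big([\La^m,\kappa]v^n-[\La^m,J]\theta_t-[\La^m,v\cdot\nabla]\theta,\
\kappa^{-1}\Theta\big).
\end{align*}
By Lemma \ref{L5}, the first term on the right is bounded above by
$C\|\theta\|_{m-1}\|\theta\|_m$. Since $v\in H$, the second term equals
$\frac12(v\cdot\nabla\kappa^{-1},\Theta^2)$, which is at most
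$C\|\theta\|_8\|\theta\|_m^2$. The commutators are estimated by Lemma
\ref{L4} and \eqref{duh}. We arrive at
$$
\frac{d}{dt}(b\Theta,\Theta)\le
C\big(\|\theta\|_{m-1}+\|\theta\|_8\|\theta\|_m\big)\|\theta\|_m .
$$
As $(b\Theta,\Theta)$ is equivalent to $\|\theta\|_m^2$ and $Z$ is
nondecreasing, integration and \eqref{duh} give
$$
\|\theta(t)\|_m\le CZ(t)+C\int_0^tZ(\tau)\,d\tau\le C(1+t)Z(t).
$$
Consequently $E_m(T)\le CZ(T)$ and $Z'\le C(1+t)\|\theta\|_8Z$. Gronwall's
inequality finishes the proof.
\end{proof}

\section{Decay estimates}

We now convert a bound on a high norm into decay of the lower norms.

\begin{prop}\label{P2}
Let $k\ge8$ and $X>0$. Suppose that a smooth solution satisfies
$|\theta(t)|_1\le c_0/2$ and $\|\theta(t)\|_k\le X$ on $[0,T]$. Then, for
$0\le j\le k$ and $0\le t\le T$,
\begin{equation}\label{dec}
\|\theta(t)\|_j\le C_kX(1+t)^{-\frac{(k-6)(k-j)}{12k}} .
\end{equation}
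\end{prop}

\begin{proof}
Consider the potential energy relative to $\rho^*$,
$$\cE(t)=\int_By\,\theta\,J\,dx .$$
The field $y\kappa(y)e$ is a gradient and so is orthogonal to $v$. Hence
\eqref{tr} and Lemma \ref{L5} give
\begin{equation}\label{pe}
\cE'=(\theta,v^n)=-(Gv,v)\le-c\|v\|^2 .
\end{equation}

The flow preserves volume. So $\rho(t)$ has the rearrangement $\rho^*$ and
the same range as $\rho^*$. On this range define $\Phi$ by
$\Phi'(\rho^*(y))=-y$. Then $\Phi''(\rho^*(y))=1/\kappa(y)$ lies between two
positive constants. Since $\int\Phi(\rho)J\,dx=\int\Phi(\rho^*)J\,dx$, we
have
$$
\cE=\int_B\big\{\Phi(\rho)-\Phi(\rho^*)-\Phi'(\rho^*)\theta\big\}J\,dx ,
$$
and therefore
\begin{equation}\label{eq}
c\|\theta\|^2\le\cE\le C\|\theta\|^2 .
\end{equation}

Next we bound $\theta$ by $v$. Let $\bar\rho(y)$ be the value of $\rho(t)$
at the point $(0,y)$ of the vertical axis. It is decreasing, because
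$\p_y\rho\le-c_0/2$. The horizontal sections of $B$ are convex, so
$$d:=|\rho-\bar\rho|_0\le C|\nabla'\rho|_0=C|\nabla'\theta|_0 .$$
The functions $\bar\rho\pm d$ are their own rearrangements. Thus
$\bar\rho-d\le\rho\le\bar\rho+d$ implies $|\rho^*-\bar\rho|_0\le d$, and so
$|\theta|_0\le2d$. The curl of \eqref{da} gives
$\p_i\theta=\p_y(Gv)^i-\p_i(Gv)^n$ for $i<n$. By Lemmas \ref{L3} and
\ref{L5} and interpolation,
$$
\|\theta\|\le C|\nabla'\theta|_0\le C|v|_1\le C\|v\|_6
\le C\|v\|^{1-6/k}X^{6/k}.
$$

Together with \eqref{pe} and \eqref{eq}, this shows that $Y=\cE/X^2$
satisfies
$$Y'\le-cY^{k/(k-6)},\qquad Y(0)\le C .$$
Hence $Y\le C(1+t)^{-(k-6)/6}$, which is \eqref{dec} for $j=0$. The general
case follows from $\|\theta\|_j\le\|\theta\|^{1-j/k}\|\theta\|_k^{j/k}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{proof}[Proof of Proposition \ref{AP}]
By \eqref{kap} and Lemma \ref{L3}, $\|\theta(0)\|_{51}\le C\varepsilon$.
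Also, the constants $C_m$ with $m\le51$ depend only on $\Om$ and $\rho_s$.
Let $T_1\le T$ be the largest time such that
\begin{equation}\label{boot}
I(T_1)\le1,\qquad\sup_{0\le t\le T_1}|\theta(t)|_1\le c_0/2 .
\end{equation}
It is positive when $\varepsilon_0$ is small. Proposition \ref{P1} gives
$E_{51}(T_1)\le C\varepsilon$. We apply Proposition \ref{P2} with $k=50$
and $j=8$. The exponent is $44\cdot42/600>3$, so
$$
\|\theta(t)\|_8\le C\varepsilon(1+t)^{-3}\qquad(0\le t\le T_1).
$$
Thus $I(T_1)\le C\varepsilon$ and $|\theta(t)|_1\le C\varepsilon$ on
$[0,T_1]$. For $\varepsilon_0$ small, both inequalities in \eqref{boot} are
strict. By continuity $T_1=T$, and \eqref{ap} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $|\theta|_2\le C\|\theta\|_8$, Proposition \ref{AP} bounds the $C^2$
norm of the maximal solution. Theorem \ref{T2} then gives $T_*=\infty$. The
estimates \eqref{main1} follow from Lemma \ref{L2} and \eqref{ap}.

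We now know that $I(\infty)<\infty$. Proposition \ref{P1} requires no
smallness, and $\kappa$ and $\theta(0)$ are smooth. Hence
$\sup_{t\ge0}\|\theta(t)\|_k<\infty$ for every $k$, and \eqref{dec} holds
for all $k\ge8$. For fixed $j$, the exponent in \eqref{dec} tends to
infinity with $k$. In view of Lemmas \ref{L3} and \ref{L5}, this proves
\eqref{main2}.
\end{proof}

\section{Instability}

In this section we prove Theorem \ref{T3}, working in $\Om$ itself. The
idea is that a steady state fixes the volume of the cap above a horizontal
point, while the initial data can prescribe a different volume.

Let $x_0$ be a highest point of $\overline\Om$. For $h<y(x_0)$, let $U_h$ be
the connected component of $\overline\Om\cap\{y>h\}$ containing $x_0$. When
$h$ is close to $y(x_0)$, the set $U_h$ contains no horizontal point other
than $x_0$. Let $h_1$ be the infimum of all $h$ with this property. It is
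finite, since $U_h=\overline\Om$ for $h$ below the lowest point. Put
$$U=U_{h_1}=\bigcup_{h>h_1}U_h,\qquad F=\overline U\cap\{y=h_1\}.$$
The only horizontal point in $U$ is $x_0$, and $\overline U=U\cup F$.

\begin{lem}\label{L7}
For $h_1<h<y(x_0)$, the section $U\cap\{y=h\}$ is a closed disc and the set
$U\cap\{y\ge h\}$ is compact and connected. The set $F$ contains a
horizontal point $x_1$. If $N(\Om)\ge3$, it also contains a point
$x_2\in\Om$.
\end{lem}

\begin{proof}
The set $F$ is not empty. Otherwise $U$ would be open and closed in
$\overline\Om$, and so would contain all horizontal points. The height is a
proper submersion from $U\setminus\{x_0\}$ onto $(h_1,y(x_0))$, and so is its
restriction to $\p\Om\cap(U\setminus\{x_0\})$. As in Lemma \ref{L1}, the
flow of a tangent vector field makes $U\setminus\{x_0\}$ a product. The
sections near $x_0$ are discs, which proves the first assertion. It also
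follows that $F$ is connected, being the decreasing intersection of the
compact connected sets $\overline{U\cap\{y<h\}}$.

Suppose that $F$ contains no horizontal point. Near each point of $F$, the
set $\overline\Om$ is then the product of a piece of the level set with an
interval of heights. So $F$ is open in $\overline\Om\cap\{y=h_1\}$. For $h$
slightly below $h_1$, the set $U_h$ consists of $\overline U$ and a thin
collar under $F$. It contains no new horizontal point, contrary to the
definition of $h_1$.

Finally, suppose that $F\cap\Om=\emptyset$. Then $U\cap\Om$ is open and
closed in $\Om$, so $\overline\Om=U\cup F$. The set $F$ now consists of the
lowest points of $\overline\Om$. These are horizontal, so $F$ is finite.
Being connected, it is a single point, and $N(\Om)=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $a=\rho_s(h_1)$. Choose $\chi\in C_c^\infty(\Om)$ with $\chi\ge0$ and
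$\chi(x_2)>0$, and let $\rho_0=\rho_s+\varepsilon\chi$. Let $W$ be the
component of $\{\rho_0<a\}\subset\overline\Om$ containing $x_0$. Since
$\rho_0\ge\rho_s$, we have $W\subset U$. Since $\rho_0(x_2)>a$, the set $W$
misses a neighborhood of the point $x_2\in\overline U$. Therefore
\begin{equation}\label{vol}
\operatorname{vol}W<\operatorname{vol}U .
\end{equation}

Fix pairwise disjoint closed neighborhoods of the horizontal points in
$\p\Om$, and call $O$ the one around $x_1$. Choose $\delta>0$ so small that
every $f$ with $|f-\rho_s|_1\le\delta$ has the following properties:
$f(x_0)<a$, $\p_yf<0$ on $\overline\Om$, and all critical points of
$f|_{\p\Om}$ lie in these neighborhoods.

Assume that $|\rho(t)-\rho_s|_1\le\delta$ on $[0,T_*)$ and that $\rho(t)$ is
bounded in $C^{1,\alpha}$. Then $T_*=\infty$ by Theorem \ref{T2}. The flow
$\eta_t$ of $u$ consists of volume-preserving diffeomorphisms of
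$\overline\Om$, and $\rho(t)\circ\eta_t=\rho_0$. The path
$t\mapsto\eta_t^{-1}(x_0)$ stays in $\{\rho_0<a\}$ and hence in $W$. So
$\eta_t(W)$ is the component of $\{\rho(t)<a\}$ containing $x_0$. Moreover,
$\rho_0=\rho_s$ on $\p\Om$. Hence $\eta_t(x_1)$ is a critical point of
$\rho(t)|_{\p\Om}$ with value $a$, and by continuity it stays in $O$.

From \eqref{ipm} we have
$$\frac{d}{dt}\int_\Om\rho\,y\,dx=-\|u\|^2 ,$$
and the integral on the left is bounded. So there are $t_j\to\infty$ with
$\|u(t_j)\|\to0$. After passing to a subsequence, $\rho(t_j)\to\rho_\infty$
in $C^1(\overline\Om)$ and $\eta_{t_j}(x_1)\to x_\infty\in O$. In the limit
$\rho_\infty e$ is a gradient, so $\nabla'\rho_\infty=0$. Also
$|\rho_\infty-\rho_s|_1\le\delta$, so $\p_y\rho_\infty<0$. Thus
$\nabla\rho_\infty$ is vertical and nowhere zero. The point $x_\infty$ is
critical for $\rho_\infty|_{\p\Om}$ and must therefore be horizontal. This
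means that $x_\infty=x_1$, and consequently $\rho_\infty(x_1)=a$.

By Lemma \ref{L7}, $\rho_\infty$ is constant on each horizontal section of
$U$. So on $U$ it is a strictly decreasing function of $y$, which tends to
$\rho_\infty(x_1)=a$ as $y\downarrow h_1$. Hence $\rho_\infty<a$ in $U$. For
$h_1<h<y(x_0)$, the compact connected set $U\cap\{y\ge h\}$ contains $x_0$
and lies in $\{\rho(t_j)<a\}$ for large $j$. It is then contained in
$\eta_{t_j}(W)$, and so
$$\operatorname{vol}(U\cap\{y\ge h\})\le\operatorname{vol}W .$$
Letting $h\downarrow h_1$, we contradict \eqref{vol}. This proves Theorem
\ref{T3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR}
G. Backus and M. Rieutord,
Completeness of inertial modes of an incompressible inviscid fluid in a
corotating ellipsoid,
\emph{Phys. Rev. E}, {\bf 95} (2017), 053116.

\bibitem{BMN}
S.A. Banihashemi, S. Mohammadkhani and H.Q. Nguyen,
Sharp stability and instability of stratified steady states for the
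incompressible porous media equation,
arXiv:2609.37397.

\bibitem{BCP}
R. Bianchini, T. Crin-Barat and M. Paicu,
Relaxation approximation and asymptotic stability of stratified solutions
to the IPM equation,
\emph{Arch. Ration. Mech. Anal.}, {\bf 248} (2024).

\bibitem{BCSW}
R. Bianchini, T. Crin-Barat, L.-Y. Shou and S. Wang,
Sharp asymptotic stability of the IPM equation in $\R^2$ via isopycnal
coordinates,
arXiv:2611.06241.

\bibitem{BJPW}
R. Bianchini, M.J. Jo, J. Park and S. Wang,
Sharp asymptotic stability of the incompressible porous media equation,
preprint, 2025.

\bibitem{CCL}
A. Castro, D. C\'ordoba and D. Lear,
Global existence of quasi-stratified solutions for the confined IPM
equation,
\emph{Arch. Ration. Mech. Anal.}, {\bf 232} (2019), 437--471.

\bibitem{CV}
Y. Colin de Verdi\`ere and J. Vidal,
The spectrum of the Poincar\'e operator in an ellipsoid,
arXiv:2305.01369.

\bibitem{CGO}
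D. C\'ordoba, F. Gancedo and R. Orive,
Analytical behavior of two-dimensional incompressible flow in porous media,
\emph{J. Math. Phys.}, {\bf 48} (2007), 065206.

\bibitem{DGL}
A.-L. Dalibard, J. Guillod and A. Leblond,
Long-time behavior of the Stokes-transport system in a channel,
\emph{Anal. PDE}, {\bf 18} (2025).

\bibitem{E}
T.M. Elgindi,
On the asymptotic stability of stationary solutions of the inviscid
incompressible porous medium equation,
\emph{Arch. Ration. Mech. Anal.}, {\bf 225} (2017), 573--599.

\bibitem{GT}
Y. Guo and I. Tice,
Almost exponential decay of periodic viscous surface waves without surface
tension,
\emph{Arch. Ration. Mech. Anal.}, {\bf 207} (2013), 459--531.

\bibitem{JK}
M.J. Jo and J. Kim,
Quantitative asymptotic stability of the quasi-linearly stratified
densities in the IPM equation with the sharp decay rates,
\emph{J. Funct. Anal.}, {\bf 286} (2024).

\bibitem{K}
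O.D. Kellogg,
On bounded polynomials in several variables,
\emph{Math. Z.}, {\bf 27} (1928), 55--64.

\bibitem{KY}
A. Kiselev and Y. Yao,
Small scale formations in the incompressible porous media equation,
\emph{Arch. Ration. Mech. Anal.}, {\bf 247} (2023).

\bibitem{LL}
S. Li and Y. Li,
Sharp asymptotic stability of the incompressible porous medium equation on
the whole plane,
arXiv:2611.14130.

\bibitem{LK}
Y. Liu and S. Kawashima,
Global existence and asymptotic behavior of solutions for quasi-linear
dissipative plate equation,
\emph{Discrete Contin. Dyn. Syst.}, {\bf 29} (2011), 1113--1139.

\bibitem{P}
J. Park,
Stability analysis of the incompressible porous media equation and the
Stokes transport system via energy structure,
\emph{Calc. Var. Partial Differential Equations}, {\bf 64} (2025).

\bibitem{S}
S. Smale,
Diffeomorphisms of the 2-sphere,
\emph{Proc. Amer. Math. Soc.}, {\bf 10} (1959), 621--626.

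\bibitem{W}
H. Whitney,
Differentiable even functions,
\emph{Duke Math. J.}, {\bf 10} (1943), 159--160.

\end{thebibliography}
\end{document}
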